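# A Self-Correcting Quantum Computer in Three Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Can a local Hamiltonian and a heat bath protect an entire quantum computation in three-dimensional space? We prove that they can. Our computer is a sequence of commuting, finite-range Hamiltonians in which one term is switched at a time. Below a constant temperature, the bath prepares the logical qubits from a product state and carries them through a universal set of gates. Nothing is measured or decoded before the final readout, and the schedule can be paused at any step for a time exponential in a power of the block size. We first give conditions under which a deformation of a Hamiltonian transports a thermally encoded state. We then construct three-dimensional codes that meet these conditions throughout a non-Clifford gate. The space overhead is polylogarithmic, and the time overhead that we prove is quasi-polynomial.

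## I. Introduction

A self-correcting quantum computer has to prepare its qubits, apply universal gates and keep the result, all without external error correction. Bombín, Chhajlany, Horodecki and Martin-Delgado proposed such a machine in seven spatial dimensions [1]. They proved that its memory is thermally stable. They assumed that the system rethermalizes between operations, and their universal gate set includes measurements. They left open how far the dimension can be lowered.

We lower it to three, remove the intermediate measurements, and prove the rethermalization. The bath is the same weak-coupling model as in Ref. [1].

**Theorem 1.** *There are constants $\beta_0,\eta,\eta'>0$ with the following property. Fix an inverse temperature $\beta\ge\beta_0$ and a bath as in Sec. III. Let $L$ be a sufficiently large member of a fixed sequence of lengths with bounded consecutive ratios. Consider any circuit of at most $N$ NOT, Hadamard and CCZ gates on at most $N$ qubits. There are Hamiltonians $H_0,\dots,H_T$, with $T=O(N^2L^4)$, on $O(NL^3)$ qubits in $\mathbb Z^3$, such that:*

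1. *Each Hamiltonian is a sum of commuting projectors. The range and the numbers of qubits and terms per lattice point are bounded by absolute constants. $H_0$ has only single-qubit terms, and consecutive Hamiltonians differ by one term.*
2. *Start in the Gibbs state of $H_0$, and hold each Hamiltonian for an arbitrary time of at least $\tau=\exp(L^{\eta/2})$. At the end, measure all qubits in the $Z$ basis. A fixed function of the outcomes reproduces the output distribution of the circuit on $|0\cdots0\rangle$ up to total variation distance*
$$N^3e^{-L^{\eta'}}+N\,t\,e^{-L^{\eta}},\tag{1}$$
*where $t$ is the total duration.*

These gates are universal for quantum computation [2]. Error $\epsilon$ is reached with $L=\mathrm{polylog}(N/\epsilon)$, in time $\exp(\mathrm{polylog}(N/\epsilon))$. The freedom in the holding times is what distinguishes this machine from active error correction. Its controller may stop, even in the middle of a CCZ gate, for a time that exceeds any fixed power of $\tau$.

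The paper is organized as follows. Section II reviews earlier work, and Sec. III describes the environment. Section IV gives conditions under which the bath transports encoded information. Section V constructs the codes and verifies the conditions. Section VI treats initialization, gates and measurement, and proves the theorem.

## II. Previous results

Thermal stability was first established for the four-dimensional toric code [3,4]. Hsin, Kobayashi and Zhu found a five-dimensional non-Abelian self-correcting code with a constant-depth CCZ gate, and left a universal gate set to future work [5]. Balasubramanian, Davydova and Lin then constructed a self-correcting memory in three dimensions [6], and Yuan made its parameters nearly optimal [7]. Both works assume a thermally encoded initial state. Reference [6] lists passive initialization and a passive three-dimensional computer as open problems. Theorem 1 gives both, at a quasi-polynomial cost in time.

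The transversal approach of Ref. [1] cannot reach three dimensions. Pastawski and Yoshida showed that a three-dimensional stabilizer Hamiltonian with a macroscopic energy barrier has no locality-preserving non-Clifford gate [8]. Our gate is a long deformation through non-Pauli Hamiltonians, so that result does not apply.

Other approaches use different resources. Adiabatic deformations of surface codes need active correction to be fault tolerant [9,10]. The two-dimensional autonomous computer of Ref. [11] uses engineered, nonthermal dissipation.

We borrow several ideas. Our codes are a variant of the hierarchical doubling of Ref. [6], with a geometry that resembles Laakso spaces [12]. Moving surface codes through one another to obtain CCZ is due to Bombín and Brown [13,14]. Its description by a twisted gauge theory is due to Davydova *et al.* [15]. Those protocols rely on active decoding. The analysis uses the random-cluster expansion [16], the chunk decomposition of Bravyi and Haah [17], and an exchange argument from disagreement percolation [18]. Relaxation within a logical sector was studied in Ref. [19] for stabilizer codes with local redundancies, which our codes lack.

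The new ingredients are the transport estimate of Sec. IV, a lattice that supports the twist at every scale, and a way to move a boundary through that lattice without creating logical qubits.

## III. Modeling the environment

Qubits live on the *sites* of a graph in which a ball $B(x,r)$ has $O(r^3)$ sites. We write $\mathcal V$ for the finite set of sites in use, and $\mathcal A(\mathcal N)$ for the operators supported on a set $\mathcal N$. Our Hamiltonians are
$$H=\sum_i(1-P_i),$$
with commuting projectors $P_i$. Each term is assigned to a site and is supported within distance $r_0=O(1)$ of it. Each site has $O(1)$ qubits and terms.

### A. Weak coupling

Every single-qubit Pauli operator $\sigma$ is coupled to its own bath. Let $\sigma_\nu$ be its component at Bohr frequency $\nu$. Observables evolve under the Davies generator [20]
$$\mathcal L=i[H,\cdot\,]+\mathcal D,\qquad \mathcal DY=\tfrac12\sum_{\sigma,\nu}h(\nu)\left(\sigma_\nu^\dagger[Y,\sigma_\nu]+[\sigma_\nu^\dagger,Y]\sigma_\nu\right),$$
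with fixed positive rates obeying $h(-\nu)=e^{-\beta\nu}h(\nu)$. The frequencies are bounded integers, and $\sigma_\nu$ acts within distance $2r_0$ of $\sigma$. Switching is sudden. Between switches, the system follows the generator of the current Hamiltonian.

Let $\pi$ be the Gibbs state and $\langle Y,Y'\rangle=\mathrm{Tr}\,\pi Y^\dagger Y'$, with norm $\|\cdot\|_\pi$. We use the standard facts that $\mathcal D$ is self-adjoint, that it commutes with $[H,\cdot\,]$, and that
$$-2\langle Y,\mathcal DY\rangle=\sum_{\sigma,\nu}h(\nu)\,\|[\sigma_\nu,Y]\|_\pi^2.\tag{2}$$
If $V$ acts on $v$ sites, commutativity of the terms gives $\|\pi^{-1/2}V\pi^{1/2}\|\le e^{O(\beta v)}\|V\|$. Hence
$$\|V'YV\|_\pi\le e^{O(\beta v)}\|V'\|\,\|V\|\,\|Y\|_\pi.\tag{3}$$

### B. The Gibbs state as a random erasure

For a set $R$ of *erased* terms, put $P_R=\prod_{i\notin R}P_i$, and let $K_R$ be its range. Expanding $e^{-\beta(1-P_i)}=e^{-\beta}+(1-e^{-\beta})P_i$ gives
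$$\pi\propto\sum_Rw(R)P_R,\qquad w(R)=(e^\beta-1)^{-|R|}.\tag{4}$$
Thus $\pi$ is a mixture of the maximally mixed states on the spaces $K_R$, with probabilities $\mu(R)\propto w(R)\,\mathrm{Tr}P_R$. We also write $R$ for the set of sites of the erased terms.

## IV. Conditions for self-correcting computation

### A. Sparse sets

Fix a large constant $Q$. A level-0 *chunk* is a site. A level-$n$ chunk is a disjoint union of two level-$(n-1)$ chunks, of total diameter at most $Q^n/2$ [17]. For $x\in R$, let $\mathrm{lev}(x)$ be the largest level of a chunk inside $R$ that contains $x$. Define
$$\mathrm{hull}_\lambda(R)=\bigcup_{x\in R}B\big(x,\lambda Q^{\mathrm{lev}(x)}\big).$$
The hull increases with $R$. Link two of its balls if they are within distance $10r_0$, and call the linked components *islands*.

A set is *$n$-sparse* if it contains less than a quarter of every level-$n$ chunk. It is then $n'$-sparse for all $n'\ge n$.

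**Lemma 2.** *Let $\lambda\ge10r_0$ and $Q\ge12\lambda$.*

*(a) If $\mathrm{lev}(x)=n\le\mathrm{lev}(y)$, the distance from $x$ to $y$ is at most $Q^n$ or greater than $Q^{n+1}/3$.*

*(b) An island whose highest level is $n$ has diameter at most $4\lambda Q^n$.*

*(c) Suppose that $\mathrm{Tr}P_{R\cup\{i\}}\le\kappa\,\mathrm{Tr}P_R$ for all $R$ and $i$. If $\beta\ge\beta_0(Q,\kappa)$, the union of two independent samples of $\mu$ fails to be $n$-sparse with probability at most $\delta_n=|\mathcal V|e^{-2^n}$.*

The proof is in Appendix A.

### B. Protected moves

Fix a large constant $\lambda$, write $[R]=\mathrm{hull}_\lambda(R)$, and choose two levels $m<M$. The bath will equilibrate regions of size $Q^m$, while a logical error will require a fluctuation of size $Q^M$.

A *move* is a sequence of Hamiltonians, each obtained from the previous one by adding or removing a term. All of them agree with a reference Hamiltonian except for terms supported in a ball $D=B(x,r_D)$, with $r_D=O(Q^m)$. Put $\Lambda=B(x,r_D+Q^m+20r_0)$. Let $P^{\rm ref}$ be the ground projector of the reference, and let $K$ be a subspace of its range with $\dim K\le8$.

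The move is *protected* if the operators $g$ on $K$ have *dressed* versions $\hat g$ as follows. The map $g\mapsto\hat g$ is a $*$-homomorphism, so $\Theta=\hat 1$ is a projector. For every Hamiltonian in the move:

- **(i)** $\mathrm{Tr}P_{R\cup\{i\}}\le\kappa\,\mathrm{Tr}P_R$, with an absolute constant $\kappa$.
- **(ii)** If $R$ is $M$-sparse and $V$ acts in a ball of radius $\lambda$, then $[V,\hat g]$ vanishes on $K_R$.
- **(iii)** If $R$ is $m$-sparse, then $\Theta K_R\subset\mathcal A([R\cup\{x\}]\cup D)K$. Moreover, $\hat gE\psi=Eg\psi$ for all $\psi\in K$ and $E\in\mathcal A([R\cup\Lambda])$.
- **(iv)** For $V\in\mathcal A(\Lambda)$ there is a scalar $c(V)$ with $P^{\rm ref}V\psi=c(V)\psi$ for all $\psi\in K$.
- **(v)** $\mathrm{Tr}\,\pi\Theta\ge1/3$.

For a state $\rho$ on $K$, define the thermal encoding
$$\mathrm{Enc}_H(\rho)\propto\sum_{R\ m\text{-sparse}}w(R)\,P_R\,\hat\rho.\tag{5}$$
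By (ii), $P_R$ commutes with every $\hat g$, so $\mathrm{Tr}P_R\hat g$ is proportional to $\mathrm{Tr}\,g$. The normalization is therefore independent of $\rho$, and (5) is a channel. By Lemma 2(c) and (v), it is within $O(\delta_m)$ of $\pi\hat\rho/\mathrm{Tr}\,\pi\hat\rho$ in trace norm.

### C. Transport by the bath

**Proposition 3.** *Let $H,H'$ be consecutive Hamiltonians of a protected move. Evolve $\mathrm{Enc}_H(\rho)$ for time $t$ under the generator of $H'$. The trace distance of the result from $\mathrm{Enc}_{H'}(\rho)$ is*
$$O_\beta\!\left(\delta_m+e^{O(\beta|\Lambda|)}\,t^{-1/2}+t\,|\mathcal V|\,\delta_M^{1/2}\right).\tag{6}$$
*If $H'=H$, the middle term is absent.*

*Proof.* Let $\pi$, $\mathcal L$ and $P_R$ refer to $H'$. The Gibbs state of $H$ is $f\pi$. Here $f$ is a function of the switched term, so it acts in $D$, commutes with every term, and has norm at most $e^{2\beta}$. Take $\|Y\|\le1$ and put $Y_t=e^{t\mathcal L}Y$.

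**Step 1.** *Dressed operators are slow.* By (ii), $\|[V,\hat\rho]\|_\pi\le2\|V\|\delta_M^{1/2}$ for local $V$. The adjoint $\mathcal L^\dagger=-i[H',\cdot\,]+\mathcal D$ is a sum of $O(|\mathcal V|)$ local commutators multiplied by local operators. It generates a contraction for $\|\cdot\|_\pi$. With (3), this gives
$$|\mathrm{Tr}\,\pi\hat\rho\,(Y_t-Y)|=O_\beta\big(t|\mathcal V|\delta_M^{1/2}\big).$$
This settles the case $H'=H$.

**Step 2.** *$Y_t$ hardly acts in $\Lambda$.* The spectral theorem gives $-\langle Y_t,\mathcal DY_t\rangle\le1/t$. By (2), $\|[\sigma,Y_t]\|_\pi=O_\beta(t^{-1/2})$ for every $\sigma$. Let $\bar Y$ be the average of $Y_t$ over conjugation by the Pauli group of $\Lambda$. It acts outside $\Lambda$ and has norm at most 1. Expand the commutator with a Pauli string one qubit at a time and use (3). The result is
$$\|Y_t-\bar Y\|_\pi=O_\beta\big(e^{O(\beta|\Lambda|)}t^{-1/2}\big).$$

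**Step 3.** *$f$ is almost uncorrelated with $\hat\rho\bar Y$.* We claim that
$$\mathrm{Tr}(\pi f\hat\rho\bar Y)\,\mathrm{Tr}(\pi\Theta)-\mathrm{Tr}(\pi f\Theta)\,\mathrm{Tr}(\pi\hat\rho\bar Y)=O_\beta(\delta_m).\tag{7}$$
Expand the left side by (4) as a sum over pairs $R,R'$. The pairs for which $U=R\cup R'$ is not $m$-sparse contribute $O_\beta(\delta_m)$. We show that the others cancel.

Fix an $m$-sparse $U$. Let $\mathcal N_{\rm in}$ consist of $D$ and the islands of $[U\cup\{x\}]$ within distance $10r_0$ of $D$. Let $\mathcal N_{\rm out}$ consist of the other islands. By Lemma 2(b), $\mathcal N_{\rm in}$ is at least $10r_0$ from both $\mathcal N_{\rm out}$ and the complement of $\Lambda$. Split $R=R_{\rm in}\cup R_{\rm out}$ accordingly.

Multiply $\mathcal A(\mathcal N_{\rm in})$ on the left by the unerased projectors that touch $\mathcal N_{\rm in}$, and call the resulting space $\mathcal B_{\rm in}$. Define $\mathcal B_{\rm out}$ likewise. The remaining projectors belong to the reference and fix $K$. So (iii) gives $\Theta K_R=\mathcal B_{\rm in}\mathcal B_{\rm out}K$.

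Take $E,E'\in\mathcal B_{\rm in}$, $F,F'\in\mathcal B_{\rm out}$ and $\psi,\psi'\in K$. Then
$$\langle EF\psi|\,f\hat\rho\bar Y\,|E'F'\psi'\rangle=c(E^\dagger fE')\,\langle\rho\psi|F^\dagger\bar YF'|\psi'\rangle.\tag{8}$$
To see this, move $\hat\rho$ onto $\psi$ by (ii) and (iii). No reference term touches both $E^\dagger fE'$ and $F^\dagger\bar YF'$. We can therefore insert $P^{\rm ref}$ between them, as in the union lemma [21], and apply (iv).

With $f$, $\rho$ and $\bar Y$ replaced by identities, (8) shows that $\Theta K_R$ is a tensor product of two Hilbert spaces. For fixed $U$, one depends only on $R_{\rm in}$ and the other only on $R_{\rm out}$. In general, (8) shows that the compression of $f\hat\rho\bar Y$ is a product operator. Thus
$$\mathrm{Tr}(P_Rf\hat\rho\bar Y)=z_{\rm in}(R_{\rm in};f)\;z_{\rm out}(R_{\rm out};\rho,\bar Y),$$
and the other three traces factor with the same two functions. Exchanging $R_{\rm out}$ and $R'_{\rm out}$ preserves $U$ and $w(R)w(R')$, and interchanges the two products in (7). This proves the claim.

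Steps 2 and 3, followed by Step 1, show that $\mathrm{Tr}(\pi f\hat\rho Y_t)$ equals $\zeta\,\mathrm{Tr}(\pi\hat\rho Y)$ up to (6). The constant $\zeta=\mathrm{Tr}(\pi f\Theta)/\mathrm{Tr}(\pi\Theta)$ does not depend on $Y$, and is bounded by (v). Taking $Y=1$ matches the normalizations. ∎

Since $\dim K\le8$, the bound also holds, up to a constant factor, when $\rho$ is entangled with other systems.

## V. Twisted codes in three dimensions

### A. The lattice

**Lemma 4.** *There are lengths $\ell_0=32,\ell_1,\ell_2,\dots$ with $32\le\ell_j/\ell_{j-1}\le42$ such that the following holds for every $k$. Put $L=16\ell_k$. There is an $L$-periodic set of integers, called* walls*, with levels $1,\dots,k+1$. The walls of level $k+1$ are the multiples of $L$.*

*(a) Consecutive walls of level $j\le k$ are $O(\ell_j)$ apart. Any two walls of level at least $j$ are at least $16\ell_{j-1}$ apart.*

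*(b) Between two walls of level greater than $j$ there is a wall of level $j$.*

*(c) Form a graph on the sites $(x,y,u)\in\mathbb Z^2\times\{0,1\}^k$. Join neighbors in the plane that have the same $u$. Also join sites that differ only in the digit $u_j$, whenever $x$ or $y$ is within 6 of a level-$j$ wall. This graph has an at most four-to-one map to $\mathbb Z^2\times[0,L]$ that sends edges to segments of length at most 3.*

The construction is in Appendix B. By (c), balls have $O(r^3)$ sites, and anything local on the graph is local in $\mathbb Z^3$. All distances below are graph distances.

### B. The codes

Regard the plane as a square cell complex. Each side of a rectangle $\Omega$ is either *closed* (included) or *open* (excluded). Let $C(\Omega)$ be the $\mathbb F_2$ cochain complex on its cells, which is the complex of its closure relative to the open sides. We use one topological fact. For a subcomplex $G$ of the closure,
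$$H^1(\bar\Omega,G)=0\iff G\text{ is connected or empty}.\tag{9}$$

Take consecutive level-$j$ walls $w<w'$ in the $x$ direction and $v<v'$ in the $y$ direction, with $j\le k$. They define a *pillow*, the rectangle with sides at $w+3$, $w'-3$, $v+3$ and $v'-3$. Its four sides are either all open or all closed. We allow each side to be displaced by one, and call the pillow *standard* if none is displaced.

The levels fall into three classes modulo 3. **We always require that one class has only open pillows and another has only closed pillows.** If every class is uniform, the *type* of the code is its set of closed classes.

A horizontal *block* has region $\Omega=(x_0,x_1)\times[0,L]$. A horizontal *strip* has region $(x_0,x_3)\times[0,L]$. Here $x_0<x_1<x_2<x_3$ are within one of consecutive multiples of $L$. Vertical codes have the axes exchanged. A block is *standard* if nothing is displaced.

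For a cell $\chi$ of $\Omega$, let $J(\chi)$ be the set of levels of the pillows containing it. The cells of the code are the pairs $(\chi,u)$ with $u\in\{0,1\}^{J(\chi)}$. Thus every pillow doubles the sheet. Define
$$d(\chi,u)=\sum(\chi',u').\tag{10}$$
The sum is over cells $\chi'\subset\Omega$ that have $\chi$ as a facet, and over $u'$ that agree with $u$ on their common digits.

Place $(\chi,u)$ at the site given by a corner of $\chi$, with absent digits set to zero. At most two digits appear or disappear in (10), and only near their walls. So $d$ is local.

Qubits live on 1-cells. Each 2-cell gives a *flux check* $Z(\partial\varphi)$, where $\partial=d^{\mathsf T}$. Each 0-cell gives a *charge check* $X(dv)$. A resting block has one Hamiltonian term for each check.

For a set $S$ of levels, let $\Omega_S$ be the part of $\Omega$ covered by pillows of every level in $S$.

**Lemma 5.** *The complex (10) is isomorphic to $\bigoplus_SC(\Omega_S)$, and $H^1(\Omega_S)=0$ for $S\neq\emptyset$.*

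*Proof.* On each pillow, write the values on the two sheets as
$$(f,\ f+g)\ \text{ if it is open},\qquad(f+g,\ g)\ \text{ if it is closed}.\tag{11}$$
Rule (10) copies a value when it enters an open pillow, and adds the two values when it leaves a closed one. In both cases $f$ is carried along, and $g$ exists only on the pillow. The tensor product of (11) over all digits gives the decomposition. The summand $S$ has a factor $g$ for each level in $S$.

A component of $\Omega_S$ is a rectangle inside a pillow of level $\min S$. By Lemma 4(b), at most one higher wall crosses that pillow in each direction. So at least one vertical side and one horizontal side of the rectangle belong to the pillow. These two sides are both open or both closed. The open sides therefore cannot be exactly an opposite pair, and (9) applies. ∎

Hence the code has one logical qubit. Its $X$ representative $\bar x$ lies in the summand $\emptyset$, on the horizontal edges of any one column. Its logical value is the *holonomy*, the sum of the $\emptyset$ component along a row. A 0-cocycle has no $\emptyset$ component, because $\Omega$ has open sides.

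### C. The twist

Let $\mathsf A$ be a horizontal block of type $\{0\}$ and $\mathsf B$ a vertical block of type $\{1\}$, both on the square $[0,L]^2$. Let $\mathsf C$ be a strip of type $\{2\}$, in either orientation, with this square in its middle. Nothing is displaced. Each pillow is closed for exactly one code, its *owner*.

Take a face $\varphi$ of the square and $u\in\{0,1\}^{J(\varphi)}$. A cochain $a$ of $\mathsf A$ gives an ordinary cochain $a_u$ on the closure of $\varphi$. Its value at $\chi$ is the sum of $a(\chi,u')$ over all $u'$ that agree with $u$ on common digits. It is zero if $\chi$ is outside the region of $\mathsf A$. Define $b_u$ and $c_u$ likewise. Using the cubical cup product, put
$$\omega(a,b,c)=\sum_{\varphi,u}(a_u\cup b_u\cup c_u)(\varphi)$$
when the degrees sum to 2. Each cell enters $O(1)$ monomials of $\omega$, together with nearby cells.

**Lemma 6.**

*(a) If the degrees sum to 1, then $\omega(da,b,c)+\omega(a,db,c)+\omega(a,b,dc)=0$.*

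*(b) $\omega$ vanishes on three cocycles of degrees $0,1,1$, in any order.*

*(c) If $\gamma$ lies in the summand $\emptyset$ of $\mathsf C$ and equals 1 on the square, then $\omega(\bar x_{\mathsf A},\bar x_{\mathsf B},\gamma)=1$.*

*Proof.* Insert (11), using unprimed variables for the owner. The sum over one digit is
$$(f+g)f'f''+g(f'+g')(f''+g'')=ff'f''+g\,(g'f''+f'g''+g'g'').$$
So $\omega$ is a sum of ordinary cup integrals of three summands $S_{\mathsf A},S_{\mathsf B},S_{\mathsf C}$. Every level in their union belongs to the set of its owner and to at least one other set. The integral runs over the faces covered by pillows of all these levels.

On the closure of this domain, extension by zero commutes with $d$ for each factor. On each boundary edge some factor vanishes. Indeed, a pillow side is open for a factor other than the owner, and a side of the square is open for $\mathsf A$ or $\mathsf B$. Stokes' theorem gives (a).

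By (a), the value in (b) depends only on cohomology classes. We may take both 1-cocycles in the summand $\emptyset$. The 0-cocycle has no such component, and no term of $\omega$ has exactly one nonempty set. This gives (b). In (c), the column $\bar x_{\mathsf A}$ crosses the row $\bar x_{\mathsf B}$ once. ∎

On basis states $|a,b,c\rangle$, define twisted charge checks for 0-cochains $\alpha,\alpha',\gamma$ of the three codes:
$$G_\alpha=X(d\alpha)(-1)^{\omega(\alpha,b,c)},\quad G_{\alpha'}=X(d\alpha')(-1)^{\omega(a,\alpha',c)},\quad G_\gamma=X(d\gamma)(-1)^{\omega(a,b,\gamma)}.$$
They are Hermitian involutions and commute with the flux checks. Those of the same code commute with each other. By Lemma 6(a), $G_\alpha$ and $G_{\alpha'}$ commute up to the sign $(-1)^{\omega(\alpha,\alpha',dc)}$, and similarly for the other pairs.

On flux-free states they therefore represent the abelian group of 0-cochains. By Lemma 6(b), **cocycles act trivially** in this representation.

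For a 0-cell $v$, let $N_v$ project onto zero flux in a neighborhood of $v$ that contains all cells entering these signs. The projectors $N_v(1+G_v)/2$ then commute on the whole Hilbert space.

Everything below also covers a single *untwisted* block or strip $\mathsf C$, with $\omega=0$ and $N_v=1$.

### D. Moving a boundary

A set $\Gamma$ of cells of $\mathsf C$ is *closed* if it contains a cell whenever it contains part of that cell's coboundary. For closed sets $\Gamma\subset\Gamma'$, the system $\mathfrak S(\Gamma,\Gamma')$ has the following checks:

- all flux checks;
- a *pin* $Z=1$ on every qubit of $\Gamma$;
- the charge check $G_v$ for every 0-cell $v\notin\Gamma'$.

Its Hamiltonian uses the projectors onto the flux checks and pins, and the projectors $N_v(1+G_v)/2$. Write $K(\Gamma,\Gamma')$ for its ground space, and put $K_\Gamma=K(\Gamma,\Gamma)$.

A *zone* $\mathcal Z$ is the set of cells of a strip over $x\le x_2$, or over $x\ge x_1$, with axes exchanged for a vertical strip. For initialization, the zone is an entire untwisted block.

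Simply advancing a straight front across a zone would create unwanted logical qubits inside the pillows. The next lemma, proved in Appendix C, gives an order that avoids them.

**Lemma 7.** *For every zone and every $j_0<k$ there are closed sets $\emptyset=\Gamma_0\subset\Gamma_1\subset\dots\subset\mathcal Z$, ending with $\mathcal Z$, such that:*

*(a) each is invariant under flipping any digit of level at most $j_0$;*

*(b) each difference $\Gamma_{i+1}\setminus\Gamma_i$ has diameter $O(\ell_{j_0})$;*

*(c) a 1-cocycle that vanishes on $\Gamma_i$ and has zero holonomy equals $d\gamma$ for some $\gamma$ that vanishes on $\Gamma_i$.*

Let $r=(a,b,c)$ be a triple of cocycles with $c$ vanishing on $\Gamma$. Write $|r\rangle_\Gamma$ for the normalized sum of the images of $|r\rangle$ under the group generated by the $G_v$, $v\notin\Gamma$. The sum is nonzero because cocycles act trivially. By Lemma 7(c), one such state for each attainable triple of holonomies gives a basis of $K_\Gamma$.

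**Lemma 8.** *Let $\Gamma\subset\Gamma'$ be members of the sequence.*

*(a) If $c$ vanishes on $\Gamma'$, the projector onto the pins of $\Gamma'\setminus\Gamma$ maps $|r\rangle_\Gamma$ to $|r\rangle_{\Gamma'}$, times a positive constant independent of $r$.*

*(b) $K(\Gamma,\Gamma')$ is spanned by the vectors $Z(z)\psi$, with $z\subset\Gamma'\setminus\Gamma$ and $\psi\in K_\Gamma$.*

*Proof.* Suppose that $d\gamma$ vanishes on $\Gamma'$. By Lemma 7(c), $\gamma$ differs by a cocycle from some $\gamma'$ that vanishes on $\Gamma'$. So $G_\gamma=G_{\gamma'}$ on flux-free states. The projector in (a) keeps exactly the terms with such $\gamma$, which proves (a).

For (b), decompose a state by the eigenvalues $(-1)^{\mathbf s_v}$ of the checks $G_v$ with $v\in\Gamma'\setminus\Gamma$. Let $\gamma$ be supported on these cells, with $d\gamma$ vanishing on $\Gamma'$. Then $G_\gamma=G_{\gamma'}=1$ on the state, so $\mathbf s\cdot\gamma=0$. By linear duality, $\mathbf s$ agrees on $\Gamma'\setminus\Gamma$ with $\partial z$ for some $z\subset\Gamma'\setminus\Gamma$. Since $\Gamma'$ is closed, $Z(z)$ disturbs no check outside it. ∎

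### E. Self-correction

The flux syndrome of a 1-cochain $e$ is the pair $(de,e|_\Gamma)$. The charge syndrome of a chain $z$ is $\partial z$ restricted to the complement of $\Gamma'$. The next lemma says that no excitation can be isolated, at any scale.

**Lemma 9.** *There are constants $K_1$ and $0<\varepsilon<1$ with the following property. Let $j\le k$ and $1\le r\le\varepsilon\ell_j$. Suppose that $\Gamma$ and $\Gamma'$ are invariant under the digits of level at most $j$.*

*(a) Suppose that a flux or charge syndrome vanishes on $B(x,K_1r)\setminus B(x,r)$. Then its part in $B(x,r)$ is the syndrome of an error supported in $B(x,K_1r)$.*

*(b) A 1-cocycle supported in $B(x,r)$ equals $d\alpha$ for some $\alpha$ supported in $B(x,K_1r)$.*

*Proof.* Project $x$ to the plane. By Lemma 4(a), once $16\ell_{i-1}>2r+20$, at most one wall of level at least $i$ in each direction comes within $r+8$ of this point. Among the next three levels of the open class there is therefore a level $i$ with no wall so close. It has $\ell_i=O(r)$, and $i\le j$ if $\varepsilon$ is small. The ball lies over one open pillow of level $i$, and the digit $u_i$ is constant on it.

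Let $\mathcal N$ be the set of cells over this pillow whose digits above level $i$ agree with those of $x$, apart from the at most two digits whose walls cross the pillow. It contains the cells of the ball. Each free digit can be flipped by walking to a nearby wall. So $\mathcal N$ lies within distance $O(\ell_1+\dots+\ell_i)=O(r)$ of $x$.

On $\mathcal N$, add the values of a cochain on the two sheets of digit $i$, and put the sum on the sheet of $x$. Set all other values to zero. By (11), this is a chain map, and it respects $\Gamma$. The other sheet carries no syndrome, so the map turns the given error into the required one. Transposition exchanges open and closed pillows, and gives the statement for charges.

For (b), the symmetry between the two sheets lets us assume that $u_i=1$ on the ball. The cocycle then lies in the summands with $i\in S$, where it is exact by Lemma 5. In these summands the cells of $\mathcal N$ span a direct summand, so we can restrict $\alpha$ to $\mathcal N$. ∎

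We now choose $\lambda$ large in terms of $K_1$ and $r_0$, and then $Q$ large in terms of $\lambda$.

**Lemma 10.** *Let $\Gamma,\Gamma',j$ be as in Lemma 9. Suppose that $R$ contains no chunk of level $n_*$, where $Q^{n_*}\le\varepsilon\ell_j$. Then every state that satisfies the checks of $\mathfrak S(\Gamma,\Gamma')$ outside $\mathrm{hull}_{3r_0}(R)$ lies in $\mathcal A(\mathrm{hull}_{\lambda/2}(R))\,K(\Gamma,\Gamma')$.*

*Proof.* We first show that a syndrome supported in $\mathrm{hull}_{\lambda_1}(R)$ comes from an error supported in $\mathrm{hull}_{K_1(\lambda_1+2)}(R)$, provided $Q$ is large.

Proceed through the levels $n=0,1,\dots$. Before stage $n$, the remaining syndrome lies in the balls of the points of level at least $n$, each enlarged by some $t_n\le Q^n$. Initially $t_0=0$. By Lemma 2(a), the points of level $n$ form clusters of diameter at most $Q^n$ that are more than $Q^{n+1}/3$ apart. The balls of one cluster lie in some $B(x,r)$ with $r=(\lambda_1+2)Q^n$.

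If no ball of higher level meets $B(x,K_1r)$, remove this part of the syndrome by Lemma 9(a). Otherwise, absorb it into such a ball by taking $t_{n+1}=t_n+(K_1+1)r\le Q^{n+1}$. After the last stage nothing remains.

Now decompose the given state by its flux syndrome, and remove that syndrome with an operator $X(e)$. The result is flux-free and satisfies the pins. It also satisfies all charge checks outside a hull with a larger constant.

Decompose this state by its charges. Since cocycles act trivially, each charge pattern is orthogonal to all cocycles that vanish on $\Gamma'$. It is therefore a charge syndrome. Remove it with an operator $Z(z)$, by a second application of the first step. ∎

While a boundary moves, the zone offers little protection against phase errors. We therefore allow arbitrary phase errors there. Define
$$\mathcal E(R)=\mathrm{span}\{Z(z)V:\ z\subset\mathcal Z,\ V\in\mathcal A(\mathrm{hull}_{2\lambda}(R))\}.$$
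For a resting block we take $\mathcal Z=\emptyset$.

**Lemma 11.** *Let $Q^M\le\varepsilon\ell_k$, and suppose that $U$ contains no chunk of level $M$. Then every $E\in\mathcal E(U)$ compresses to a scalar on $K_\emptyset$. If the zone is an entire block, the compression is diagonal in the holonomy basis.*

*Proof.* Let $P$ project onto $K_\emptyset$. It suffices to treat $E=X(e)Z(z)$, with $e$ in the hull and $z$ in the union of the hull and the zone. Then $PEP=0$ unless $de=0$. In that case $e$ is a cocycle on each island separately.

By Lemmas 2(b) and 9(b), $e=d\alpha$ with $\alpha$ supported in a hull with a larger constant. The product of the checks $G_v$ over $v\in\alpha$ is $X(e)$ times a diagonal operator supported near $\alpha$. This product is absorbed by $P$. Hence $PEP$ is a combination of operators $PZ(z')P$, with $z'$ supported in the zone and a still larger hull. The islands of that hull have diameter at most $Q^M\le L/16$.

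Such an operator vanishes unless $\partial z'=0$. If $\partial z'=0$, it is diagonal in the holonomy basis, and it is the identity when $z'$ has even overlap with $\bar x$ in each code. The cycle $z'$ splits into cycles. Each lies in one island, or in the zone together with the islands that touch it. Unless the zone is an entire block, each misses some representative $\bar x$. ∎

We use two kinds of moves.

- A *pin move* passes between consecutive sets $\Gamma\subset\Gamma'$ of Lemma 7. It removes the charge terms in $\Gamma'\setminus\Gamma$ one at a time, and then adds the pins. It may also be run backward. Its reference system is $\mathfrak S(\Gamma,\Gamma)$.
- A *local move* removes the terms of one Hamiltonian in a ball of constant radius, and then adds those of another. The two Hamiltonians agree elsewhere. Their ground spaces are equal, or are related by one gate in the ball.

The ends of a local move are always *presentations* of a system $\mathfrak S(\Gamma,\Gamma)$, possibly conjugated by a local circuit of bounded depth. A presentation has the same ground space as the system, and each check is implied by the terms within distance $r_0$ of it. The presentations that we need are listed in Sec. VI.

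We take $K=K_\Gamma$, except during initialization, when $K$ is spanned by $|0\rangle_\Gamma$. We choose $j_0$ minimal with $Q^m\le\varepsilon\ell_{j_0}$, so that $r_D=O(Q^m)$.

**Proposition 12.** *Suppose that $Q^M\le\varepsilon\ell_k$ and $|\Lambda|+1\le2^M/4$. Then, for $\beta\ge\beta_0$ and large $L$, all these moves are protected.*

*Proof.* Condition (i) is proved in Appendix D. Conjugation by a bounded-depth circuit changes supports by $O(1)$, which the margins between $\lambda/2$, $\lambda$ and $2\lambda$ absorb. So we may ignore it.

Call a set *admissible* if it contains less than half of every level-$M$ chunk. The union of two admissible sets contains no such chunk, and $\mathcal E(R)^\dagger\mathcal E(R')\subset\mathcal E(R\cup R')$. Lemma 11 thus gives the Knill–Laflamme conditions [22] for all admissible $R$ at once. The formula
$$\hat g\,E\psi=E\,g\psi,\qquad\psi\in K_\emptyset,\ E\in\mathcal E(R),\ R\text{ admissible},\tag{12}$$
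therefore defines a $*$-homomorphism on the span of these vectors. We extend it by zero. During initialization we use only $g\propto|0\rangle\langle0|$, which commutes with the diagonal compressions.

The projector onto the pins of $\Gamma$ belongs to $\mathcal E(\emptyset)$. By Lemma 8(a), it transfers (12) and Lemma 11 from $K_\emptyset$ to $K_\Gamma$. An $M$-sparse set stays admissible when $\Lambda$ and one more site are added. This gives (iv) and the second part of (iii).

Every Hamiltonian in the move enforces the checks of $\mathfrak S(\emptyset,\mathcal Z)$, except near $x$ in a local move. The zone is invariant under all digits. Lemma 10 with $j=k$ and Lemma 8(b) give $K_R\subset\mathcal E(R\cup\{x\})K_\emptyset$ for $M$-sparse $R$. Multiplication by a local operator only adds one site to this set. Now (12) gives (ii).

In a pin move, every Hamiltonian enforces $\mathfrak S(\Gamma,\Gamma')$. In a local move, it enforces $\mathfrak S(\Gamma,\Gamma)$ away from $x$. Lemma 10 with $j=j_0$ and Lemma 8(b) give $K_R\subset\mathcal A([R\cup\{x\}]\cup D)K_\Gamma$ for $m$-sparse $R$. During initialization, $\Theta$ annihilates the vectors built on a ground state of holonomy 1. This completes (iii).

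Outside initialization, $\Theta=1$ on $K_R$ for $M$-sparse $R$, which gives (v). During initialization the system is a CSS code. The strings $c$ allowed by $P_R$ form a vector space, and each has a correction $e$ in the hull with $de=dc$. Cocycles in the hull have zero holonomy. So the holonomy of $c+e$ is a well-defined linear function of $c$, and it vanishes on coboundaries. The projector $\Theta$ selects its kernel. Hence $\mathrm{Tr}P_R\Theta\ge\frac12\mathrm{Tr}P_R$, and (v) follows. ∎

**Joining moves.** At either end of a move, Lemma 10 shows that $K_R$ is obtained from the current ground space by operators in $[R]$. By (iii), the operator $P_R\hat\rho$ acts as $E\psi\mapsto E\rho\psi$ on the vectors of $K_R$ built on $K$, and as zero on their complement in $K_R$. So the encoding does not depend on which move or zone supplied the dressing.

Let $u\in\mathcal A(D)$ be the operator relating the logical spaces at the two ends. It is a gate, the identity, or the normalized projector of Lemma 8(a). Since $\hat gEu\psi=Eug\psi$, the move implements $\rho\mapsto u\rho u^\dagger$, and the backward move implements its inverse.

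The same description shows that the encoding of decoupled systems is the product of their encodings, up to $O(\delta_m)$.

## VI. Self-correcting quantum computers

Each lattice point holds a fixed number of qubits, enough for several codes to overlap. An unused qubit is *blank*: its only term is a pin. Initially all qubits are blank.

### A. Initialization

Add the flux checks of a block to its blank qubits by local moves. The ground state is unchanged, and the result is $\mathfrak S(\mathcal Z,\mathcal Z)$, where $\mathcal Z$ is the entire block. Then run the sequence of Lemma 7 backward.

The moves take $|0\rangle_{\mathcal Z}$ to $|0\rangle_\emptyset$. We obtain a resting block that thermally encodes $|0\rangle$.

### B. Sweeps and the CCZ gate

Place a block in the third square of a strip $\mathsf C$. The qubits over the first two squares are blank, and they form the qubits of a zone $\mathcal Z$. Using local moves, insert the flux checks of the strip, replacing the truncated ones along the edge of the block. In the untwisted case this gives the Hamiltonian of $\mathfrak S(\mathcal Z,\mathcal Z)$.

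In the twisted case, $\mathsf A$ and $\mathsf B$ rest on the middle square, and we make two more passes of local moves.

1. Multiply each charge term by $N_v$ and by the projectors of the nearby pins. The pins set $c=0$ on the middle square. Each resulting term is therefore the same operator whether it is written with the twisted or the untwisted check.
2. Read the terms as twisted, and remove the pin factors.

At every stage the terms commute and present $\mathfrak S(\mathcal Z,\mathcal Z)$.

Now unpin $\mathcal Z$ by Lemma 7, reaching $\mathfrak S(\emptyset,\emptyset)$. Then pin the opposite zone, and undo the preparatory passes. The block ends in the first square. We call this a *sweep*.

To find its logical action, let $\bar x^{(1)}$ and $\bar x^{(3)}$ be representatives of $\mathsf C$ in the first and third squares. For bits $\bar a,\bar b,\bar c$, put
$$r^{(i)}=(\bar a\,\bar x_{\mathsf A},\ \bar b\,\bar x_{\mathsf B},\ \bar c\,\bar x^{(i)}).$$
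The twist vanishes on the initial and final ground spaces. So the first half of the sweep takes the ordinary codeword $|\bar a\bar b\bar c\rangle$ to $|r^{(3)}\rangle_\emptyset$. The second half takes $|r^{(1)}\rangle_\emptyset$ to the ordinary codeword $|\bar a\bar b\bar c\rangle$.

We have $\bar x^{(1)}+\bar x^{(3)}=d\gamma$, where $\gamma$ lies in the summand $\emptyset$ and equals 1 between the two representatives. Applying $G_\gamma$ and Lemma 6(c) gives
$$|r^{(3)}\rangle_\emptyset=(-1)^{\bar a\bar b\bar c}\,|r^{(1)}\rangle_\emptyset.$$
**The twisted sweep is therefore a logical CCZ gate.**

An untwisted sweep is the logical identity, but it can change the code. Give the pillows that meet the third square the data of the initial block, and give all others the data of the final block. By Lemma 4(b), no pillow meets both end squares. A sweep can thus remove or introduce displacements. It can also switch one class between open and closed, provided the other two classes are of opposite kinds. Such switches connect all six types.

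### C. The remaining gates

A local circuit of bounded depth is executed one gate at a time, by local moves from $H$ to $uHu^\dagger$. No unitary pulse is needed.

*NOT* is the circuit $X(\bar x)$.

*Translation* of a block by one lattice unit is a layer of swaps with blank qubits. For the analysis, we carry the graph along with the block and assign each blank to the site of its partner.

*Hadamard* uses the duality that shifts cell centers by $(\frac12,\frac12)$. It sends $(p,q)$ to $[p+1,q]$ and $[p,q]$ to $(p,q+1)$, and it transposes (10). First sweep a horizontal block into a translate of $(-1,L)\times[0,L]$. Apply a Hadamard to each qubit, and swap each qubit to its dual position. The result is a vertical block on $[0,L]\times(0,L+1)$, of complementary type, with pillow sides displaced by at most one. The logical $X$ and $Z$ have been exchanged. A further sweep makes the block standard. Vertical blocks are treated symmetrically.

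After changing types, we can apply CCZ to any three blocks that do not all have the same orientation. Keep an ancilla $|1\rangle$ in each orientation. This gives CZ between any two blocks, and then SWAP from CZ and Hadamard gates. Swapping with a spare block changes the orientation in which a qubit is stored. So CCZ is available on every triple.

### D. Measurements

Measure every qubit of a resting block in the $Z$ basis. By Lemma 10, the outcome has the form $c_0+e$. Here $c_0$ is a cocycle whose holonomy is the logical outcome, and $e$ lies in the hull of an $m$-sparse set.

Two such decompositions of the same string have the same holonomy. Indeed, their difference is a cocycle supported on small islands, which is exact by Lemma 9(b). The logical outcome is therefore a function of the measured string.

### E. Proof of Theorem 1

Park the blocks in a row, and translate them to a workspace for each gate. A sweep, a layer of gates and a unit translation each take $O(L^3)$ switches. Hence $T=O(N^2L^4)$. Lemma 4(c) gives the geometric claims.

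Put $\eta=1/(2\log_2Q)$, and choose the levels so that
$$Q^M=\Theta(L),\quad Q^M\le\varepsilon\ell_k,\qquad Q^m=\Theta(L^{\eta/8}).$$
Then
$$2^M=\Theta(L^{2\eta}),\qquad2^m=\Theta(L^{\eta^2/4}),\qquad|\Lambda|=O(L^{3\eta/8}).$$
Proposition 12 applies for large $L$. Each move involves $|\mathcal V|=O(L^3)$ sites. For holding times of at least $\tau=\exp(L^{\eta/2})$, the middle term of (6) is at most $\exp(-L^{\eta/2}/3)$.

Apply Proposition 3 to each holding interval, both for the active blocks and for the $O(N)$ resting blocks. Decoupled blocks evolve independently, and errors in trace norm add. With $\eta'=\eta^2/5$, their sum is bounded by (1) once $L$ is large. ∎

## VII. Conclusions

Three spatial dimensions suffice for a self-correcting quantum computer. Initialization and all gates are performed by switching local couplings, and the thermal bath is the only mechanism that removes errors. Every intermediate Hamiltonian protects the data for a time exponential in a power of $L$.

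The result has limits. The holding time comes from a crude estimate of how long the bath takes to equilibrate a ball, and it makes the total time quasi-polynomial. We have not proved a polynomial bound. The couplings are exact, spatially nonuniform and externally scheduled, and the bath is described by the Davies equation. The constants, including the critical temperature, have not been optimized. A polynomial running time and stability under generic perturbations are the natural next questions.

## Appendix A: Proof of Lemma 2

(a) This is the argument of Ref. [17]. At any intermediate distance, level-$n$ chunks containing $x$ and $y$ would be disjoint. Their union would have diameter at most $Q^{n+1}/3+Q^n\le Q^{n+1}/2$. It would be a chunk of level $n+1$ containing $x$.

(b) Use induction on $n$. Delete the balls of level $n$. The remaining linked components have diameter at most $4\lambda Q^{n-1}\le Q^n/3$, and there are none if $n=0$.

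Two level-$n$ centers that are linked directly, or through one such component, are at most $Q^{n+1}/3$ apart. By (a), they are within $Q^n$. This relation is transitive, again by (a). So all level-$n$ centers of the island are within $Q^n$ of each other. Adding their balls and the attached components gives the bound.

(c) The hypothesis gives $\mu(R\cup\{i\})\le\kappa(e^\beta-1)^{-1}\mu(R)$. Hence any given $v$ sites all lie in the union of two independent samples with probability at most $q^v$, where $q=O(\kappa e^{-\beta})$.

Let $c_n$ bound the number of level-$n$ chunks through a site. Then $c_0=1$ and $c_n\le O(Q^{3n})\,c_{n-1}^2$. It follows that $c_n\le A^{2^n}$ for a constant $A=A(Q)$. The failure probability is at most $|\mathcal V|(2Aq^{1/4})^{2^n}$, which is at most $\delta_n$ for large $\beta$. ∎

## Appendix B: Proof of Lemma 4

We construct integer offsets $s_j(x)\ge0$ as a word in the vectors $(s_1,\dots,s_k)$. The *home* value of $s_j$ is $16^j$. Let $W_0$ consist of 32 copies of the home vector, and put
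$$W_j=W_{j-1}^{16}\,D_j\,W_{j-1}^{16}.$$
In the excursion $D_j$, the offset $s_j$ descends from home to zero in unit steps, rests there for 13 positions, and climbs back. The middle of the rest is a level-$j$ wall. Whenever $s_j$ has 2-adic valuation $4i+2$ with $1\le i<j$, we freeze it and insert a copy of $W_i$. That copy changes only $s_1,\dots,s_i$. Repeat $W_k$ periodically, and put $\ell_j=|W_j|$.

Clearly $\ell_j\ge32\ell_{j-1}$. There are $16^{j-i}/8$ values below $16^j$ with valuation $4i+2$. Therefore
$$|D_j|\le2\cdot16^j+13+\tfrac14\sum_{1\le i<j}16^{j-i}\ell_i\le10\,\ell_{j-1},$$
and $\ell_j\le42\ell_{j-1}$.

Every $W_{j'}$ with $j'\ge j$ begins and ends with $W_j$. Between consecutive copies of $W_j$, an excursion makes $O(16^j)$ steps, with $O(16^{j-i})$ insertions of $W_i$ for each $i<j$. This stretch has length $O(\ell_j)$.

A wall of level $j\le k$ is flanked on both sides by 16 copies of $W_{j-1}$, inside a copy of $W_j$ that has no other wall of level at least $j$. Two multiples of $L$ are separated by 16 copies of $W_k$. These observations give (a) and (b).

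For (c), use the map
$$(x,y,u)\longmapsto\Big(x,\ y,\ \sum_ju_j\min\{s_j(x),\,2s_j(y)\}\Big).$$
A step in the plane changes at most one offset by one, so it changes the height by at most 2. A digit can be flipped only where its coefficient is zero. The height is at most $\sum_j16^j\le L$.

At each $x$, at most one offset is neither at home nor frozen. The others have distinct even valuations. Home values have valuation $4j$, and nested insertions use different valuations $4i+2$.

Fix $(x,y)$ and the at most two digits that are exceptional at $x$ or at $y$. Each remaining coefficient is either some $s_j(x)$, with even valuation, or some $2s_j(y)$, with odd valuation. Their valuations are all distinct, so their subset sums are distinct. The height determines the remaining digits, and the map is at most four-to-one. ∎

## Appendix C: Proof of Lemma 7

Call the levels above $j_0$ *coarse* and the others *fine*. Let $S$ be a set of coarse levels and $\Xi$ a component of $\Omega_S$. The *piece* $\Xi$ consists of the cells over $\Xi$ whose coarse digits equal 1 exactly on $S$. The pieces partition the cells. We call $\Xi=\Omega$ the *main piece*.

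The *weight* of a piece is the number of open pillows that define it minus the number of closed ones. By (10), $d$ maps a piece into itself and into pieces of larger weight. Within a piece, $d$ is the coboundary of the code built on $\Xi$ from the fine pillows alone.

**The order.** Cut the plane into closed *tiles* along the coarse walls, using the lines $x_i$ in place of the nearby multiples of $L$. Treat the pieces in order of increasing weight. Within a piece, pin all its cells over one tile at a time, until its part in the zone is exhausted.

Let $G\subset\bar\Xi$ be the union of the open sides of $\Xi$ and the tiles pinned so far. Whenever $G$ is nonempty, choose a next tile that touches it.

For a piece other than the main one, the initial $G$ is connected or empty, and the final $G$ is connected or empty. This follows from (9) and Lemma 5, applied to $\Xi$ and to its part outside the zone. So the rule can be followed, and it keeps $G$ connected.

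For the main piece the rule can also be followed, because the zone is a rectangle containing an open side. Every component of $G$ then contains one of the two open sides.

The resulting sets $\Gamma_i$ are closed, by the ordering of weights. They are invariant under fine digits. Each step concerns one tile and one value of the coarse digits, so it has diameter $O(\ell_{j_0})$. This proves (a) and (b).

**Cohomology of a piece.** As in Lemma 5, the unpinned part of a piece is
$$\bigoplus_{S'\text{ fine}}C\big((\Xi\setminus G)\cap\Omega_{S'}\big).$$
For $S'=\emptyset$, (9) shows that $H^1$ vanishes, except in the main piece. There $G$ has at most two components, and $H^1$ is detected by the holonomy.

For $S'\ne\emptyset$, let $\xi$ be a component of $\Xi\cap\Omega_{S'}$. It lies in a pillow of level $\min S'$, which at most one higher wall crosses in each direction. Its open sides form a connected or empty set. If $\xi$ is entirely pinned or entirely unpinned, its $H^1$ vanishes. Otherwise there are two cases.

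- Two tile boundaries cross $\xi$. Its four sides then belong to the pillow. The pinned part is a union of closed quadrants, which is connected and touches the boundary of $\xi$.
- One tile boundary crosses $\xi$, say a vertical one. Both vertical sides then belong to the pillow, so they are both open or both closed. The pinned part is a half of $\xi$, and it touches both horizontal sides and one vertical side.

In both cases the pinned part and the open sides together form a connected set. So $H^1$ vanishes by (9).

**Property (c).** Let $e$ be a cocycle that vanishes on $\Gamma_i$ and has zero holonomy. Its restriction to an occupied piece of lowest weight is a cocycle of that piece. For any piece but the main one, it is a coboundary there. Subtracting the full coboundary clears that piece, and otherwise changes only pieces of larger weight. It does not change the holonomy.

By (11), the holonomy involves only the main piece and pieces defined entirely by closed pillows. The latter have negative weight, so they have been cleared when we reach the main piece. The restriction to the main piece then has zero holonomy, and is also a coboundary. Continuing through the weights clears $e$ completely. ∎

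## Appendix D: Proof of condition (i)

Up to conjugation by a circuit, every term that we use is a product of $O(1)$ projectors. These are $Z$-parity constraints, each within one code, and at most one factor $(1+G_v)/2$. In a given Hamiltonian, the $G_v$ can be taken all twisted or all untwisted.

Fix $R$, and let $n$ be the number of surviving charge checks. They commute on the subspace defined by the surviving parity constraints. Expanding their projectors gives
$$\mathrm{Tr}P_R=2^{-n}\sum(-1)^{\omega(\alpha,b,c)+\omega(a,\alpha',c)+\omega(a,b,\gamma)}.$$
Here $a,b,c$ obey the surviving parity constraints, and $\alpha,\alpha',\gamma$ are cocycles supported on the surviving charge checks. The exponent is a trilinear form $\Phi$ in
$$(\alpha,a)\in U_1,\qquad(\alpha',b)\in U_2,\qquad(\gamma,c)\in U_3.$$

The following estimate is standard for the bias of a trilinear form [23]. The sum equals $|U_1|$ times the number of pairs $(u_2,u_3)$ for which $\Phi(\cdot,u_2,u_3)$ vanishes on $U_1$. Replace $U_1$ by a hyperplane. The first factor is halved. The second is multiplied by a number in $[1,2]$, because for fixed $u_2$ at most one linear condition on $u_3$ is removed. So the sum is multiplied by a number in $[\frac12,1]$. The same holds for $U_2$ and $U_3$.

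Erasing one more term lowers $n$ by at most one. It may shrink a space of cocycles, which cannot increase the sum. It enlarges the spaces of $a,b,c$ by $O(1)$ dimensions. Hence $\mathrm{Tr}P_R$ grows by at most a constant factor. ∎
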